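# Egalitarian temporal elections below the quadratic exponent

Claude

*Autonomous unpublished manuscript*

## Abstract

Elkind, Neoh and Teh showed that maximizing egalitarian welfare in a temporal election is fixed-parameter tractable in the number $n$ of agents. Their algorithm is triply exponential in $n$, and general integer programming results reduce this to $n^{O(n^2)}$. We give a randomized exact algorithm with dependence $n^{O(n^{3/2})}$, and $2^{O(n\log^3 n)}$ when there are two projects. The same bounds hold for Closest String with $n$ strings, over arbitrary and binary alphabets respectively. In particular, the ILP Hypothesis of Rohwedder and Węgrzycki is false for randomized algorithms.

## 1. Introduction

A temporal election has $n$ agents, a set of projects, and $\ell$ timesteps. At each timestep every agent approves some projects, and one project is selected. An agent's utility is the number of timesteps at which she approves the selection. Egalitarian welfare is the minimum utility, and utilitarian welfare is the sum.

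### Previous results

Running times in this introduction omit factors polynomial in the input length.

Elkind, Neoh and Teh [1] prove that maximizing egalitarian welfare is NP-hard. Their main exact algorithm (Theorem 3.2) applies Lenstra's theorem to a program with $O(2^{n+2^n})$ variables.

The best bound we know of is $n^{O(n^2)}$. It follows from the combinatorial $n$-fold algorithm of Knop, Koutecký and Mnich [2], or from the exact matroid algorithm of Eisenbrand, Rohwedder and Węgrzycki [3]. For two projects, an algorithm of Rohwedder and Węgrzycki [5], refining Eisenbrand and Weismantel [4], gives $2^{O(n^2)}$.

The quadratic exponent is a recognized barrier. The *ILP Hypothesis* [5] states that, for every $\varepsilon>0$, integer programs with $d$ equations, bounded variables and coefficients $O(1)$ cannot be solved in time $2^{O(d^{2-\varepsilon})}$. It is equivalent to the same statement for binary Closest String [5], which is a special case of egalitarian welfare with two projects.

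Recently, Chen, Mao and Zhang [6,7] obtained time $f(d)\Delta^{O(d)}$ for bounded programs with coefficients at most $\Delta$. These results treat $d$ as fixed and leave $f$ unspecified. Jansen, Ohnesorge and Schumacher [9] obtain time $(\tau d\Delta)^{O(d)}$ for combinatorial $n$-fold programs with $\tau$ blocks. In an election, $\tau$ is the number of distinct timesteps and can be exponential in $n$. Neither bound breaks the barrier.

### New results

**Theorem 1.** An outcome of maximum egalitarian welfare can be found, with probability at least $1/2$, in time

- (a) $n^{O(n^{3/2})}$ for any number of projects;
- (b) $2^{O(n\log^3 n)}$ for two projects.

The same bounds hold for maximizing utilitarian welfare subject to arbitrary lower bounds on individual utilities, such as the proportionality constraints of [1].

We prove this for a more general problem. An instance of *Vector Choice* consists of nonempty sets $V_1,\dots,V_\ell\subseteq\mathbb Z^d\cap[-d,d]^d$, with $d\ge2$, and a target $b$. We call $t$ a *round* and the elements of $V_t$ its *options*. An *outcome* picks an option $X_t$ in each round. It is a *solution* if $\sum_tX_t=b$.

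**Theorem 2.** There is a randomized algorithm that outputs only solutions, and finds one with probability at least $1/2$ if one exists. It takes time

- (a) $d^{O(d^{3/2})}$ in general;
- (b) $2^{O(d\log^3d)}$ if every $|V_t|\le2$.

*Proof of Theorem 1 from Theorem 2.* Put $d=n+1$. Represent a project at a timestep by the indicator vector of its approvers, followed by their number. For each agent $i$, add $\ell$ rounds with options $\{0,-e_i\}$. The target $(\delta_1,\dots,\delta_n,u)$, with $\delta_i\ge 0$, is attainable exactly when some election outcome has utilitarian welfare $u$ and gives each agent $i$ utility at least $\delta_i$. Try all $u\le n\ell$. For egalitarian welfare, also try all common values $\delta_1=\dots=\delta_n\le\ell$. ∎

Closest String is the case where positions are timesteps and letters are projects, so Theorem 1 applies to it.

Theorem 2(b) also decides feasibility of bounded integer programs with $d$ equations and coefficients of absolute value at most $d$. Indeed, a feasible program has a solution within $\ell_1$-distance $d^{O(d)}$ of an LP vertex [4], so each variable can be replaced by $d^{O(d)}$ binary ones. This refutes the ILP Hypothesis for randomized algorithms. We do not derandomize.

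The exponent in (b) is optimal up to a factor $n^{o(1)}$, unless 3-SAT with $n$ clauses has a randomized $2^{O(n^{1-\varepsilon})}$ algorithm. This follows from the reduction in [1, Theorem 3.3].

### Approach and credit

We first make the solution unique. We then repeatedly discard options, allowing the solution to use discarded options in a limited number of rounds. Uniqueness implies that either the solution is near the boundary of the relaxation, or there is a hidden coordinate that we can append.

This division into interior, boundary and hidden-coordinate cases, with a reserve of items to repair rounding errors, appears in fixed dimension in [6,7]; see also Jin and Mao [8]. Macbeath regions, which we use in Section 6, appear in [7,8]. The use of flat directions goes back to Lenstra [13]. Our contribution is to handle many options per round and to bound the branching as the dimension grows.

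## 2. Tools and preprocessing

Logarithms are to base 2. A *fractional outcome* picks a distribution over options in each round. Sums over rounds extend linearly to fractional outcomes. The *width* of a function on a set is its maximum minus its minimum. We use linear programming and the following standard facts.

- **Vertex rounding.** Given a fractional outcome and a linear map to $\mathbb R^D$, some fractional outcome with the same image has at most $D$ non-integral rounds.
- **Steinitz lemma [10].** Vectors in $\mathbb R^d$ of norm at most 1 and sum zero can be ordered so that all partial sums have norm at most $d$.
- **Isolation [11].** Give each of $N$ elements an independent uniform weight in $\{1,\dots,2N\}$. Any fixed nonempty family of subsets has a unique minimum-weight member with probability at least $1/2$.
- **Flatness [12].** If a nonempty compact convex set in dimension $D\ge1$ misses a full-rank lattice, then some nonzero linear functional, integral on the lattice, has width $O(D^2)$ on the set.
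- **Mixed-integer programming [13].** A rational mixed-integer linear program with $D$ integer variables can be solved in time $D^{O(D)}$ times a polynomial in its size.

**Reducing the size.** If no fractional outcome has sum $b$, reject. Otherwise vertex rounding gives an outcome $Y$ with $\|\sum_tY_t-b\|_\infty\le2d^2$.

Let $X$ be a solution differing from $Y$ in the fewest rounds. The nonzero vectors $X_t-Y_t$, together with $\sum_tY_t-b$, sum to zero. If there were more than $N_0=(4d^3+1)^d$ of them, two partial sums in a Steinitz ordering would coincide. This would split them into two nonempty zero-sum parts. Undoing the part that avoids the extra vector would give a closer solution. So $X$ differs from $Y$ in at most $N_0$ rounds.

For each nonzero vector $u$, mark $N_0$ rounds with $Y_t+u\in V_t$, or all such rounds if there are fewer. A change by $u$ in an unmarked round can be moved to an unchanged marked round. We may therefore fix all unmarked rounds to $Y$, which leaves $d^{O(d)}$ options in total.

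**Making the solution unique.** Append isolation weights as coordinate $d+1$, and try each of the $d^{O(d)}$ possible total weights. If the instance is feasible, then with probability at least $1/2$ one of these instances has exactly one solution.

From now on **$X$ denotes this unique solution**. The rest of the algorithm is deterministic, and its time bounds hold whether or not uniqueness does.

**Parameters.** Let the integer $\Delta_i\ge1$ bound the absolute value of coordinate $i$, so that $\prod_i2\Delta_i=d^{O(d)}$. We use integers $q$ and $W$, with $q$ above a sufficiently large absolute constant, such that

$$W\ge q^{16},\qquad (3W^3)^{d+1}\prod_i2\Delta_i\le2^q. \tag{1}$$

We also keep integers $R,A,F$ that never decrease and satisfy

$$W^9\le R\le A\le WR,\qquad 0\le F\le A/q^2. \tag{2}$$

Their values are chosen in Sections 5 and 6.

## 3. The common framework

### States

A *state* consists of:

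- a nonempty *core* $C_t\subseteq V_t$ for each round;
- a vector $a_t(v)\in\mathbb Q^k$ of *features* for each $v\in C_t$;
- a lattice $\mathcal L\subseteq\mathbb Q^k$, not necessarily of full rank;
- an estimate $c\in\mathbb Q^k$ of the feature totals.

Round $t$ is *active* if $|C_t|\ge2$. A *move* of round $t$ is a vector $a_t(v)-a_t(v')$ with $v,v'\in C_t$, possibly zero. **Every move will lie in $\mathcal L\cap[-1,1]^k$.**

Initially $C_t=V_t$, $a_t(v)_i=v_i/(2\Delta_i)$, $c_i=b_i/(2\Delta_i)$, and $\mathcal L=\prod_i(2\Delta_i)^{-1}\mathbb Z$. Cores only shrink, and features are only appended.

Let $P$ be the set of fractional outcomes supported on the cores, and let $a(x)$ be the feature total of $x\in P$. Define

$$K=\{x\in P:\|a(x)-c\|_\infty\le A\},\qquad B=[-1,1]^k\cap\operatorname{span}(\text{moves}).$$

For $\lambda\in\mathbb R^k$, define

$$\|\lambda\|=\max_{y\in B}\lambda\cdot y,\qquad H(\lambda)=\max_{x\in P}\lambda\cdot a(x),$$

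$$\operatorname{gap}_t(\lambda,v)=\max_{v'\in C_t}\lambda\cdot\bigl(a_t(v')-a_t(v)\bigr).$$

The following objects depend on $X$ and are used only in the analysis. The set of *exceptions* is $E=\{t:X_t\notin C_t\}$. A *completion* is an outcome in $P$ that agrees with $X$ outside $E$. The *slack* of $\lambda$ is

$$s(\lambda)=\sum_{t\notin E}\operatorname{gap}_t(\lambda,X_t).$$

Gaps, slack and $\|\lambda\|$ depend only on the projection of $\lambda$ onto the span of the moves. Whenever we search for $\lambda$, we take it in that span.

After $i$ features have been appended, put

$$r=(q-i)qW^2\le W^3,\qquad \Psi=|\mathcal L\cap[-r,r]^k|.$$

Initially $\Psi\le2^q$, by (1). Lemma 4 will show inductively that $\Psi\le2^q$ and $i<q$ throughout.

The algorithm proceeds in stages:

1. *Clean* the state.
2. If no round is active, *finish*.
3. Otherwise apply a *lift* if one exists, and a *cut* if not.

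To "guess" means to branch over all possibilities. A branch is abandoned if a required linear program is infeasible or the conditions for a cut fail.

### Cleaning

To *freeze* a round is to replace its core by one of its options.

**Lemma 3.** By freezing at most $q^2(F+W^8)$ rounds, we can reach a state that either has no active round or has both of the following.

1. A matrix $\Gamma$ whose columns $\gamma_1,\dots,\gamma_D$ are nonzero moves, with $1\le D\le q$; an outcome $Y\in P$; and vectors $\sigma_t(v)\in\mathbb Z^D\cap[-q,q]^D$ such that
$$a_t(v)-a_t(Y_t)=\Gamma\sigma_t(v)\qquad(v\in C_t).$$
2. A family of $F+W^8$ disjoint *bundles*, each of at most $q$ active rounds. For every bundle and every $j$, the vector $\gamma_j$ is a sum of one move from each round of the bundle.

*Proof.* Call a family of vectors *dissociated* if its subset sums are distinct. Since $\Psi\le2^q$ and $r\ge q+1$, a dissociated family of moves has at most $q$ members. A vector that cannot be added to a dissociated family is a $\{0,\pm1\}$-combination of it.

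Let $T_0$ be the set of active rounds. Given $T_i$, extract $F+W^8$ bundles in succession. For each, take a maximal dissociated family of moves from distinct unused rounds of $T_i$, and let the bundle be those rounds. Let $T_{i+1}$ be the remaining rounds. By maximality, every bundle can express every move of $T_{i+1}$ as in item 2.

Let $\Gamma_i$ be a maximal dissociated family of moves of $T_{i+1}$. Stop at the first $i$ for which every move of $T_i$ is an integer combination of $\Gamma_i$ with coefficients in $[-q,q]$.

If we do not stop at $i$, some move $g_i$ of $T_i$ is not a sum of at most $q$ moves of $T_{i+1}$. Suppose this happens for $i=0,\dots,q$. Then $g_0,\dots,g_q$ are dissociated, because a signed relation would express its first term as such a sum. This is impossible, so we stop at some $i\le q$.

Freeze the rounds of $T_0\setminus T_i$ and take $\Gamma=\Gamma_i$. If $T_i\ne\varnothing$, it has a nonzero move, so $D\ge1$. ∎

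Write $\sigma(x)$ for the total of the vectors $\sigma_t$ under $x$. Thus $a(x)=a(Y)+\Gamma\sigma(x)$. Rounding coefficients with respect to $\Gamma$ also gives

$$\operatorname{span}(\text{moves})\subseteq\mathcal L+qB. \tag{3}$$

### Lifts

A *lift* is a vector $\varphi=w-\Gamma^{\mathsf T}\mu$, with $w\in\mathbb Z^D$ and $\mu\in\mathbb Q^k$, such that:

- $w$ does not vanish on $\ker\Gamma$;
- $\|\varphi\|_1\le W^{-5}$;
- $W^4\varphi\cdot\sigma(x)$ has width at most $A/2$ on $K$.

To apply it, append the feature $W^4\varphi\cdot\sigma_t(v)$. Its estimate is its total at a vertex of $K$. Replace $\mathcal L$ by

$$\{(y,\,W^4(j-\mu\cdot y)):y\in\mathcal L,\ j\in\mathbb Z\}.$$

All moves lie in this lattice, and their new coordinate has absolute value at most $2q/W\le1$.

### Cuts

A sequence $f_1,\dots,f_h\in\mathbb R^k$ is *triangular* if there are $z_1,\dots,z_h\in B$ with

$$f_i\cdot z_i\ge q^3,\qquad f_j\cdot z_i=0\quad(j<i).$$

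A *cut* uses a nonempty triangular sequence with every $\|f_i\|\le W$.

In each core, keep the options $v$ with $\operatorname{gap}_t(f_i,v)\le1$ for all $i$. If there are none, freeze the round. Append the features $f_i\cdot a_t(v)$, and extend $\mathcal L$ by the same linear maps. The estimate for each new feature is its maximum total over the new cores.

The condition on moves is preserved. The cut creates at most $\sum_i s(f_i)$ exceptions, where slack is measured before the cut.

**Lemma 4.** On every branch, each appended feature divides $\Psi$ by at least $q$. Hence at most $q/\log q$ features are appended, there are at most $q$ stages, and $k\le2q/\log q\le q/4$.

*Proof.* Let $\Pi$ be the projection onto the old coordinates of the points counted by the new $\Psi$. This projection is injective; for a lift, use $W^4>2r$. The radius decreases by $qW^2$. So it suffices to find $y\in\mathcal L$ with $\|y\|_\infty\le W^2$ such that the sets $\Pi+jy$, $0\le j<q$, are disjoint.

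Consider the feature $f_i$ of a cut. By (3), choose a lattice point $y\in\frac12W^2z_i+qB$. Its coordinates from before the cut are at most $W^2$ in absolute value. So are those for $f_1,\dots,f_{i-1}$, which are at most $qW$. Moreover,

$$f_i\cdot y\ge q^3W^2/2-qW>2r.$$

Since $|f_i|\le r$ on $\Pi$, the translates are disjoint.

For a lift, choose $u\in\ker\Gamma$ with $\varphi\cdot u=1/q$. Put $y=\Gamma\lfloor u\rfloor=\Gamma(\lfloor u\rfloor-u)$, so $\|y\|_\infty\le q$. Modulo 1, the number $-\mu\cdot y$ equals $\varphi\cdot\lfloor u\rfloor$, which is within $W^{-5}$ of $1/q$. Thus for $0<j<q$, the distance from $j\mu\cdot y$ to $\mathbb Z$ is at least $1/q-qW^{-5}>2/W$. On $\Pi$, the functional $\mu$ is within $1/W$ of an integer. The translates are again disjoint.

Finally, $\Psi\ge1$, and (1) gives $d+1\le q/\log q$. ∎

### Accuracy

Call a run *good* if:

- at all times $|E|\le A/q^2$;
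- at all times at most $F$ exceptions are active;
- every functional used in a cut has slack at most $A/q^2$.

**Lemma 5.** As long as a run is good, $K$ contains a completion $\widetilde X$.

*Proof.* Start with $\widetilde X=X$, and change an entry only when it leaves the core. When a feature is appended, its total at $\widetilde X$ is within $A/2$ of its estimate. For a lift this follows from $\widetilde X\in K$. For a cut the error is at most $s(f_i)+|E|\le 2A/q^2$.

Each later cleaning or cut changes at most $|E|$ entries, and each change alters the total by at most 1. There are at most $2q$ such operations, so the error stays at most $A/2+2A/q\le A$. ∎

### Finishing

Suppose no round is active, and let $Y$ be the only core outcome. On a good run, every partial sum of the vectors $X_t-Y_t$ has coordinate $i$ bounded by $2\Delta_iA$ in absolute value. Dynamic programming over these partial sums finds $X$, using at most

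$$2^q(3A)^{d+1} \tag{4}$$

states per round.

### Finding triangular sequences

Given a polytope $Z$ of functionals, *greedy selection* builds a triangular sequence from $Z$. Having chosen $f_1,\dots,f_h$, let

$$B_0=\{y\in B:f_1\cdot y=\dots=f_h\cdot y=0\}.$$

This polytope has at most $3^k$ vertices. For each vertex $y$, maximize $f\cdot y$ over $Z$. If some value is at least $q^3$, append a maximizing vertex of $Z$ and continue.

When no extension exists, we have $h\le k$ and

$$|f\cdot y|\le q^3\qquad(f\in Z,\ y\in B_0). \tag{5}$$

Choose vertices $y_1,\dots,y_h$ of $B$ maximizing $|\det(f_i\cdot y_j)|$. The maximum is nonzero by triangularity, and Cramer's rule gives

$$B\subseteq\sum_{j=1}^h[-1,1]y_j+(h+1)B_0. \tag{6}$$

### Cost of the operations

Cleaning takes time $q^{O(q)}$ by enumerating coefficient vectors. Upper bounds on $H$, on $\|\cdot\|$, and on widths over $K$ have explicit linear formulations, using auxiliary variables and LP duality.

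To find a lift, take a basis of $\ker\Gamma$ consisting of integer vectors. For each basis vector $u$, solve the mixed-integer program given by the two bounds on $\varphi$ and the constraint $w\cdot u\ge1$. There are $D\le q$ integer variables. Since the bounds are symmetric under negation, this finds a lift if one exists.

For bit lengths, let $\beta\ge q$ bound the lengths of the numerators and of a common denominator of the state. A vertex $x$ of $K$ has at most $2k$ non-integral entries, so $a(x)$ and $\sigma(x)$ have $q^{O(1)}\beta$ bits. Every functional, or pair $(w,\mu)$, is chosen from a polyhedron in $O(q)$ variables whose defining inequalities have that many bits. It can therefore be chosen with $q^{O(1)}\beta$ bits [14, Chapters 10 and 17], by imposing box bounds and minimizing lexicographically.

Each stage thus multiplies $\beta$ by $q^{O(1)}$, and $\beta\le q^{O(q)}$ throughout. Cleaning, lifting, cutting and greedy selection each take time $q^{O(q)}$. Computing the vectors in (6) costs an additional factor $3^{kh}$.

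## 4. The consequence of uniqueness

**Lemma 6.** Consider a cleaned state on a good run, with at least one active round. Either a lift exists, or there is $\lambda^*$ with $\|\lambda^*\|=1$ and $s(\lambda^*)\le R$.

*Proof.* Suppose there is no such $\lambda^*$, so $s(\lambda)\ge R\|\lambda\|$ for all $\lambda$. Take $\widetilde X\in K$ from Lemma 5. Put $z=a(\widetilde X)$ and $L=W^7$.

**Step 1: a reserve.** At least $W^8$ bundles contain no exception. Assign $4L$ of them to each $\gamma_j$. A bundle assigned to $\gamma_j$ has two settings, *on* and *off*, whose feature totals differ by $\gamma_j$. Let $S$ be the union of the assigned bundles. Then $|S|\le4Lq^2\le W^8\le R/4$.

Fix a setting of $S$ in which exactly $2L$ bundles are on for each $j$. Let $P^*\subseteq P$ consist of the fractional outcomes that use this setting on $S$ and agree with $\widetilde X$ on $E$. For every $\lambda$,

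$$\max_{x\in P^*}\lambda\cdot(a(x)-z)\ge s(\lambda)-2|S|\,\|\lambda\|\ge\tfrac R2\|\lambda\|.$$

By separation,

$$z+\tfrac R2B\subseteq a(P^*). \tag{7}$$

**Step 2: a lattice-free set.** Define

$$Q=\{\sigma(x)+e:\ x\in P^*,\ \|e\|_\infty\le L,\ a(x)+\Gamma e=z\}.$$

This is a compact convex subset of $\sigma(\widetilde X)+\ker\Gamma$, nonempty by (7). We claim that it has no integer point.

Suppose $\xi=\sigma(x)+e$ is one. Vertex rounding gives an integral $x'\in P^*$ with $\|\sigma(x')-\sigma(x)\|_\infty\le2q^2$. The vector $\theta=\xi-\sigma(x')$ is integral, and $\|\theta\|_\infty<2L$.

For each $j$, reset the reserve so that exactly $2L+\theta_j$ of its $4L$ bundles are on. This can be done in at least two ways, giving distinct outcomes. Each has feature total $a(x')+\Gamma\theta=z$ and agrees with $\widetilde X$ on $E$.

Replace their entries on $E$ by those of $X$. The original coordinates, rescaled, are among the features, so we obtain two distinct solutions. This contradicts uniqueness and proves the claim.

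In particular $\ker\Gamma\ne0$, since otherwise $Q=\{\sigma(\widetilde X)\}$. Apply flatness in $\ker\Gamma$ to $Q-\sigma(\widetilde X)$ and the lattice $\Lambda=\mathbb Z^D\cap\ker\Gamma$. Since $\mathbb Z^D/\Lambda$ is torsion-free, the resulting functional extends to some $w\in\mathbb Z^D$. It does not vanish on $\ker\Gamma$, and has width at most $q^3$ on $Q$.

**Step 3: extending the width bound.** Put

$$K^*=\{x\in P^*:\|a(x)-z\|_\infty\le3A\},\qquad \Omega=\sigma(K^*)-\sigma(K^*)+[-L,L]^D.$$

Consider $u=\sigma(x)-\sigma(x')+e\in\Omega\cap\ker\Gamma$, and let $\eta=1/(6W)$. By (2) and (7), some $x''\in P^*$ satisfies

$$a(x'')-z=-\eta\,(a(x')-z).$$

Both points

$$\frac{\sigma(x'')+\eta\sigma(x')}{1+\eta},\qquad \frac{\sigma(x'')+\eta(\sigma(x)+e)}{1+\eta}$$

belong to $Q$, and they differ by $\eta u/(1+\eta)$. Therefore $|w\cdot u|\le q^3(6W+1)\le W^2$.

The set $\Omega$ is a symmetric convex body. By Hahn–Banach, the restriction of $w$ to $\ker\Gamma$ extends to a functional $\varphi$ with $|\varphi|\le W^2$ on $\Omega$. It has the form $w-\Gamma^{\mathsf T}\mu$, and $\mu$ can be taken rational because the constraints are rational and linear. Since $[-L,L]^D\subseteq\Omega$, we have $\|\varphi\|_1\le W^{-5}$.

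Finally, any $x\in K$ becomes a point of $P^*$ after resetting at most $|S|+F$ rounds. That point lies in $K^*$, because its feature total is within $2A+|S|+F\le3A$ of $z$. Each reset changes $W^4\varphi\cdot\sigma$ by at most 1. The width of this function on $K$ is therefore at most

$$W^6+2(|S|+F)\le A/2.$$

Thus $\varphi$ is a lift. ∎

It remains to find suitable cuts with little branching.

## 5. Any number of options: proof of Theorem 2(a)

If many independent directions have moderately small slack, we cut along all of them and tolerate more exceptions. Otherwise a few guessed numbers locate a direction with very small slack.

Take $W=q^{16}$ and $q=\Theta(d\log d)$ satisfying (1). Put $g=\lceil\sqrt d\,\rceil$. Start with $R=W^9$, and always set $F=q^5R$ and $A=q^{11}R$.

### Choosing a cut

Suppose the run is good so far and no lift exists. Take a vertex $x^0$ of $K$, and define the computable function

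$$\tilde s(\lambda)=H(\lambda)-\lambda\cdot a(x^0).$$

Then

$$\tilde s(\lambda)-s(\lambda)=\lambda\cdot\bigl(a(\widetilde X)-a(x^0)\bigr)+\sum_{t\in E}\operatorname{gap}_t(\lambda,\widetilde X_t).$$

We have $a(\widetilde X)-a(x^0)\in2AB$, and each gap is 1-Lipschitz in $\|\cdot\|$. Hence $\tilde s-s$ is $3A$-Lipschitz and vanishes at zero. The polytope

$$Z=\{\lambda:\|\lambda\|\le1,\ \tilde s(\lambda)\le4A\}$$

therefore contains the vector $\lambda^*$ of Lemma 6, and $s\le7A$ on $Z$.

Run greedy selection on $q^{16}Z$, stopping if it finds $g$ functionals.

**Case 1: it finds $g$ functionals.** Each has slack at most $7q^{16}A=7q^{27}R$. Multiply $R$ by $q^{24}$, update $F$ and $A$, and cut with these functionals. There is no branching.

**Case 2: it stops with $h<g$ functionals.** Compute $y_1,\dots,y_h$ as in (6). Partition $[-1,1]$ into closed intervals of length $q^{-13}$, and guess one containing $\lambda^*\cdot y_j$ for each $j$. Let $\lambda$ minimize $\tilde s$ among the points of $Z$ consistent with these guesses.

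For correct guesses, (5) and (6) give

$$\|\lambda-\lambda^*\|\le hq^{-13}+2(h+1)q^{-13}\le q^{-12}.$$

Thus $\|\lambda\|\ge1/2$. Since $\tilde s(\lambda)\le\tilde s(\lambda^*)$, the Lipschitz bound gives

$$s(\lambda)\le s(\lambda^*)+3Aq^{-12}\le2R.$$

Cut with the single functional $2q^3\lambda$, whose slack is at most $4q^3R$.

### The correct branch is good

We claim that the slacks of all cut functionals used so far sum to at most $F$, and to at most $F/2$ immediately after Case 1.

In terms of the old $R$, Case 1 raises this sum to at most $q^5R+7gq^{27}R\le q^{29}R/2$, which is half the new $F$. Until $R$ next changes, Case 2 adds at most $q\cdot4q^3R\le F/2$. This proves the claim.

Only cuts create active exceptions, so there are at most $F$ of these. Cleanings create at most $q\cdot q^2\cdot2F=2q^8R$ further exceptions. Thus $|E|\le q^9R=A/q^2$. By induction the branch is good, and it finds $X$.

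### Running time

By Lemma 4 there are at most $q/\log q$ cuts. Each has $q^{O(g)}$ branches, giving $2^{O(qg)}$ branches in total.

Case 1 appends $g$ features, so it occurs at most $q/(g\log q)$ times on any branch. Hence $\log A=O(\log q+q/g)$, and (4) is $2^{O(q+dq/g)}$. The total time is

$$2^{O(qg+dq/g+q\log q)}=d^{O(d^{3/2})}.\qquad∎$$

## 6. Two options: proof of Theorem 2(b)

Now an active round has $C_t=V_t$, so it cannot be an exception. The completion $\widetilde X$ is unique. With $z=a(\widetilde X)$, we have exactly

$$s(\lambda)=H(\lambda)-\lambda\cdot z.$$

The only unknown is the vector $z$, and we can reuse information about it between stages.

Set

$$J=\lceil\log q\rceil,\quad W=q^{16(J+1)},\quad R=W^9,\quad A=WR,\quad F=0,\quad R_j=q^{16j}R.$$

Choose $q=\Theta(d\log^2d)$ satisfying (1).

### Candidates

We maintain a finite set $U$ containing $z$, initially $\{c\}$. Its points are *admissible*, meaning that they lie in $a(K)$ and in the coset of $\mathcal L$ containing the totals of core outcomes.

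There are at most $2^q(3A)^k=2^{O(q\log q)}$ admissible points. We can enumerate them coordinate by coordinate, testing membership in $a(K)$ by linear programming.

Suppose an operation is known to create at most $\nu$ exceptions. It changes the old coordinates of $z$ by a vector in $\nu B$, where $B$ is taken before the operation. We then replace $U$ by all admissible points of the new state whose old coordinates lie in $U+\nu B$. We use $\nu=0$ for a lift and $\nu=q^2W^8$ for a cleaning.

### Choosing a cut

For $u\in U$, define

$$p_u(\lambda)=H(\lambda)-\lambda\cdot u+R\|\lambda\|\ \ge\ R\|\lambda\|.$$

While there are $u,u'\in U$ and $\lambda$ with

$$\lambda\cdot(u'-u)>p_u(\lambda)/2, \tag{8}$$

perform a *measurement*. Divide the range of $\lambda$ on $U$ into $q^5$ equal intervals, guess one containing $\lambda\cdot z$, and restrict $U$ accordingly. Condition (8) is tested by one linear program per pair $u,u'$.

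When no measurement applies, fix $u\in U$. The failure of (8) for $(u,z)$ and $(z,u)$ gives

$$p_z/2\le p_u\le2p_z. \tag{9}$$

For each $j=1,\dots,J+1$, run greedy selection to completion on $Z_j=\{\lambda:p_u(\lambda)\le R_j\}$. Let $h_j$ be the length of the resulting sequence.

Lemma 6 and (9) give $q^3\lambda^*\in Z_1$, so $h_1\ge1$. Since every $h_j\le q/4$, there is a least $j\le J$ with

$$h_{j+1}\le2h_j,$$

and it has $h_j\ge1$. Cut with the sequence from $Z_j$. Its functionals have norm at most $R_j/R\le W$ and slack at most $2R_j$. Use $\nu=qR_j$ to update $U$.

On the correct branch, the total number of exceptions is at most $2qR_J+q^3W^8\le A/q^2$, because $A=q^{16}R_J$. So that branch is good.

**Lemma 7.** The correct branch makes $O(q)$ measurements.

*Proof.* Define the symmetric convex sets

$$M=\{y\in AB:|\lambda\cdot y|\le p_z(\lambda)\text{ for all }\lambda\},\qquad G=\operatorname{conv}(U-U)+q^{-5}M.$$

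We have $RB\subseteq M$. Under every operation, the new $B$ projects into the old $B$, and the slack of a functional on the old coordinates does not increase. So the new $M$ projects into the old $M$.

Let $\rho$ start at $q^4$. Decrease it by $q$ at each measurement and by 1 at each cleaning or cut. We track

$$\Theta=|\mathcal L\cap\rho G|\ge1$$

over at most the first $q^2$ measurements, during which $\rho>0$. Initially $\rho G\subseteq AB$, so $\Theta\le2^{O(q)}$ by (1).

*A measurement divides $\Theta$ by at least $q$.* Let $\omega=\lambda\cdot(u_1-u_2)>0$ be the width of $\lambda$ on the old $U$, with $u_1,u_2\in U$. By (8), $p_z(\lambda)\le p_u(\lambda)+\omega\le3\omega$. On the new set $\rho G$, therefore,

$$|\lambda\cdot y|\le q^4(q^{-5}\omega+3q^{-5}\omega)<\omega/2.$$

Its translates by the lattice vectors $i(u_1-u_2)$, $0\le i<q$, are disjoint and lie in the old set.

*A lift multiplies $\Theta$ by at most $W^{O(1)}$.* The new set projects into the old one. Its new coordinate is bounded by $3q^4A$ in absolute value, so at most $W^{O(1)}$ lattice points lie over each old one.

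For a cleaning or cut, the new set projects into

$$(\rho-1)G+2q^4\nu B, \tag{10}$$

where all quantities refer to the old state. This projection is injective on lattice points.

*A cleaning does not increase $\Theta$.* Here $2q^4\nu B\subseteq q^{-5}RB\subseteq G$, so (10) lies in $\rho G$.

*A cut from $Z_j$ multiplies $\Theta$ by at most $W^{O(h_j)}$.* Take $B_0$ and the vectors $y_i$ from greedy selection on $Z_{j+1}$. By (5), homogeneity and (9),

$$\frac{R_{j+1}}{2q^3}B_0\subseteq M.$$

By (6), each point of $2q^4\nu B=2q^5R_jB$ is the sum of

- a combination of the $y_i$ with coefficients bounded by $2q^5R_j$, and
- a point of $2q^6R_jB_0\subseteq4q^{-7}M$.

Round the coefficients to integers, and then round the combination to $\mathcal L$ using (3). The rounding error lies in $2qB\subseteq q^{-7}M$. Thus $2q^4\nu B$ is covered by at most

$$(4q^5R_j+1)^{h_{j+1}}=W^{O(h_j)}$$

lattice translates of $q^{-5}M\subseteq G$. So (10) is covered by that many lattice translates of $\rho G$, as required.

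Altogether, $\Theta$ grows by a factor at most $W^{O(1)}$ per appended feature. By Lemma 4, the product of these factors is $W^{O(q/\log q)}=2^{O(q\log q)}$. Each measurement divides $\Theta$ by at least $q$, so only $O(q)$ measurements occur. For large $q$ this is below $q^2$, so the argument covers the whole branch. ∎

Abandon any branch that exceeds the bound of Lemma 7. There are then $(q^5)^{O(q)}$ branches. Each takes time $2^{O(q\log q)}$, including the candidate updates and the final dynamic program (4). Since $q=\Theta(d\log^2d)$, the total is $2^{O(d\log^3d)}$. This completes the proof of Theorem 2. ∎
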